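# Non-classical groups exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-abelian group that is a quasiminimal pregeometry structure. It gives simple quasiminimal groups in every uncountable cardinality, all in one quasiminimal excellent class. This settles the existence problem for non-classical groups of Hyttinen, Lessmann and Shelah. It also refutes the conjecture that quasiminimal groups are abelian, and answers Pillay and Tanović's question on regular groups. We further construct non-commutative quasiminimal division rings in every characteristic.

## 1. Introduction

An uncountable structure is *quasiminimal* if each of its definable subsets is countable or co-countable. An infinite structure $M$ *carries an $\omega$-homogeneous pregeometry* if it has a pregeometry $\mathrm{cl}$ of dimension $|M|$ with the following property: for every finite $A$, the automorphisms of $(M,\mathrm{cl})$ fixing $A$ pointwise are transitive on $M\setminus\mathrm{cl}(A)$. A non-abelian group carrying such a pregeometry is *non-classical* [HLS].

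Reineke [R] proved that minimal groups are abelian. Whether this survives beyond first-order logic has been a basic obstacle in non-elementary geometric stability theory. The group and field interpretation theorems of Hyttinen, Lessmann and Shelah [HLS] all allow an exception, namely that a non-classical group is interpretable. Kangas [K1] finds groups in Zariski-like structures, and names the possible existence of non-classical groups as the obstacle to classifying these structures. Her field theorem [K2] has the same exception.

The problem has been posed in three forms.

- Do non-classical groups exist? (Hyttinen [Hy]; [HLS, §1].) If they do, [HLS, §1] asks whether a non-commutative division ring can carry an $\omega$-homogeneous pregeometry.
- Is every quasiminimal group abelian? (Maesono [Ma]; Conjecture 1 of Gogacz and Krupiński [GK].)
- Is every regular group abelian? (Pillay and Tanović [PT].)

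**Previous results.** A non-classical group has unstable theory, and its central quotient is torsion-free with two conjugacy classes [Hy, HLS]. Its pregeometry cannot be locally modular (Haykazyan [Ha]). Moconja [Mo] proved that the second and third questions are equivalent. He also proved commutativity for quasiminimal pure groups with a $\emptyset$-definable partial order having uncountable chains. In the other direction, Gogacz and Krupiński [GK] built a group of size $\aleph_1$ with two conjugacy classes and countable centralizers, and left open whether it is quasiminimal.

We settle all of these questions.

**Theorem A.** *There is a quasiminimal excellent class, in a countable language, whose members are expansions of groups. Its unique model $G$ of any given uncountable cardinality has the following properties.*

1. *If $C\subseteq G$ is closed and $a\notin C$, then $\langle C,a\rangle=C*\langle a\rangle$.*
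2. *For every $A\subseteq G$, the automorphisms of $(G,\mathrm{cl})$ fixing $A$ pointwise are transitive on $G\setminus \mathrm{cl}(A)$. Closures of finite sets are countable.*
3. *$G$ is torsion-free, and all its non-identity elements are conjugate.*

*In particular, $G$ is simple, quasiminimal and non-classical.*

The monster model of a quasiminimal group is regular [GK, §1], so non-abelian regular groups exist.

Theorem A takes place in exactly the setting of [K1, K2]. In that setting, therefore, a one-dimensional group with a unique generic type need not be abelian. Moreover, the non-solvable two-dimensional group $G\times G$ acts faithfully and 2-transitively on the one-dimensional set $G$. So the classical classification of such actions fails in quasiminimal classes.

**Theorem B.** *In every characteristic there is a countable non-commutative division ring carrying an $\omega$-homogeneous pregeometry, and a non-commutative quasiminimal division ring of cardinality $\aleph_1$.*

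We do not claim that these examples are Zariski-like. Excellence is meant in Zilber's sense, as in [BHHKK].

**Method and credits.** If the group algebra of $G$ lies in a division ring $D$, each $g\in G$ has a differential $dg$ in a $D$-vector space. Linear dependence of differentials is a pregeometry. It is an algebraic form of the $L^2$-closure studied by Jaikin-Zapirain [J], and the use of such cocycles to prove freeness goes back to Peterson and Thom [PeT].

We make this pregeometry homogeneous by repeated amalgamation, in the spirit of Hrushovski [Hr]. Division rings for the amalgams come from Cohn's coproducts, as in [LL, FS]. The main difficulty is to iterate the process, because we must control the division subrings generated by *arbitrary* subgroups. The flatness theorem of Section 3 gives this control. Our use of derivations follows Bergman–Dicks [BD] and Schofield [Sc]. Lemmas 4.1 and 7.3 use a coalgebra argument modelled on Sweedler's [Sw].

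## 2. Division rings and derivations

Fix a countable commutative field $k$. Rings are $k$-algebras, maps and actions are $k$-linear, and $\otimes$ means $\otimes_k$. All groups, rings and modules are countable, except when we pass to uncountable models.

A *fir* is a ring whose left and right ideals are free of unique rank. Submodules of free modules over a fir are free. An $n\times n$ matrix is *full* if it is not a product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix.

**Fact 2.1** (Cohn; see [C1, Chapters 2 and 7] and [C2, Chapter 5]).

1. *If $R$ is a fir, then universally inverting all full matrices gives a division ring $\mathcal U(R)\supseteq R$.*
2. *The coproduct of a family of division rings over a common division subring is a fir. So is the tensor ring of a bimodule over a division ring.*

Write $A\circ_CB=\mathcal U(A*_CB)$. A homomorphism of firs that keeps full matrices full extends to their division rings. This applies to isomorphisms and to inclusions of retracts. A derivation from $R$ into a $\mathcal U(R)$-bimodule $N$ extends to $\mathcal U(R)$: regard it as a homomorphism to the square-zero extension $\mathcal U(R)\oplus N$.

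For a division subring $B$ of a ring $R$, let $\Omega_{R/B}=\ker(R\otimes_BR\to R)$. The map $r\mapsto r\otimes1-1\otimes r$ is the universal derivation vanishing on $B$. Let $R\to K$ be a homomorphism to a division ring. The sequence
$$0\to\Omega_{R/B}\otimes_RK\to R\otimes_BK\to K\to0$$
is exact and its middle term is free. Hence
$$\operatorname{Tor}_1^R(K,K)=\ker\big(K\otimes_R\Omega_{R/B}\otimes_RK\to K\otimes_BK\big).\tag{1}$$
Whether this group vanishes is unaffected by enlarging $K$.

Call $R\to K$ *epic* if its image generates $K$ as a division ring. Call it *étale* if, in addition, $\operatorname{Tor}_1^R(K,K)=0$. For an epic homomorphism, the map in (1) has image $\Omega_{K/B}$. Taking $B=k$, we see that an epic homomorphism is étale if and only if every derivation from $R$ into a $K$-bimodule extends to $K$. Such extensions are unique.

**Lemma 2.2.** *Let $R$ be a fir and let $R\to K$ be epic. Then $K=\mathcal U(R)$ if and only if $R\to K$ is étale. In particular, if $K$ is generated by division subrings $A,B\supseteq C$, then $K=A\circ_CB$ if and only if the natural map*
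$$K\otimes_CK\to(K\otimes_AK)\oplus(K\otimes_BK)\tag{2}$$
*is injective.*

*Proof.* Derivations extend to $\mathcal U(R)$, so $R\to\mathcal U(R)$ is étale.

Conversely, let $R\to K$ be étale. Let $M$ be an $n\times n$ matrix over $R$ with $Mv=0$ for some nonzero $v\in K^n$. Put $Y=\sum Rv_i\subseteq K$. The kernel $N$ of $R^n\to Y$ is free and contains the rows of $M$. Since $\operatorname{Tor}_2^R=0$, the group $\operatorname{Tor}_1^R(K,Y)$ embeds in $\operatorname{Tor}_1^R(K,K)=0$. So $K\otimes_RN$ embeds in the hyperplane of $K^n$ annihilating $v$. Thus $N$ has rank less than $n$, and $M$ is not full. All full matrices are therefore invertible over $K$, which gives $K=\mathcal U(R)$.

For $R=A*_CB$, universal properties give $\Omega_{R/B}=R\otimes_A\Omega_{A/C}\otimes_AR$. Hence $K\otimes_R\Omega_{R/B}\otimes_RK$ is the kernel of $K\otimes_CK\to K\otimes_AK$. By (1), $\operatorname{Tor}_1^R(K,K)$ is the kernel of (2). ∎

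**Lemma 2.3** (Artin's argument). *Let $A,B$ be division subrings of $K$. Let $s$ be an automorphism of $K$ that fixes $A$ pointwise and preserves $B$, and suppose $C=B^s\subseteq A$. Then $A\otimes_CB\to K$ and $B\otimes_CA\to K$ are injective.*

*Proof.* Take a shortest nontrivial relation $\sum a_ib_i=0$ with the $a_i$ right independent over $C$. Normalize it so that $b_1=1$. Applying $s$ and subtracting shows that all $b_i$ lie in $C$, a contradiction. The other side is symmetric. ∎

## 3. Systems of division rings

A *$G$-field* is a division ring $E$ with an action of the group $G$. Write $E\rtimes G$ for the skew group ring.

**Definition 3.1.** A *system* on $G$ assigns to each $G$-field $E$ an étale homomorphism $E\rtimes G\to E(G)$. We require that every $G$-embedding $E\to L$ extend to an embedding $E(G)\to L(G)$ fixing $G$.

Fix a system on $G$. For $H\le G$, let $E(H)$ be the division subring of $E(G)$ generated by $E$ and $H$.

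Put $K=E(G)$, and make $K\otimes_EK$ a right $G$-module by $(u\otimes v)g=ug\otimes g^{-1}v$. For a left $kG$-module $N$, define the $K$-bimodule
$$T(N)=(K\otimes_EK)\otimes_{kG}N=K\otimes_{E\rtimes G}(N\otimes K),$$
where $G$ acts diagonally on $N\otimes K$. In particular,
$$T(k[G/H])=H_0(H;K\otimes_EK)=K\otimes_{E(H)}K.\tag{3}$$
Tensoring a free $kH$-resolution of $k$ with $K$ gives a free $(E\rtimes H)$-resolution of $K$. Therefore
$$\operatorname{Tor}_1^{E\rtimes H}(K,K)=H_1(H;K\otimes_EK).\tag{4}$$

**Theorem 3.2.** *The functor $T$ is exact. That is, $K\otimes_EK$ is a flat $kG$-module.*

*Proof.* For a $kG$-module $N$, let $k\langle N\rangle$ be its tensor algebra and put $L_N=\mathcal U(E\otimes k\langle N\rangle)$. This is a $G$-field. Put $K'=L_N(G)\supseteq K$. Inside $K'$, the elements of $N$ commute with $E$ and satisfy $gng^{-1}=g\cdot n$. So there is a $K$-bimodule map
$$\mu_N:T(N)\to K',\qquad (u\otimes v)\otimes n\mapsto unv.$$

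We claim that $\mu_N$ is injective. Consider the bimodule $K'\otimes_KT(N)\otimes_KK'$, which contains $T(N)$. There is a derivation $\delta$ from $L_N$ into this bimodule with
$$\delta(E)=0,\qquad \delta(n)=(1\otimes1)\otimes n\quad(n\in N).$$
It satisfies $\delta(g\cdot x)=g\delta(x)g^{-1}$, since this holds on generators. It therefore extends to $L_N\rtimes G$ with $\delta(G)=0$, and then to $K'$ by étaleness. The extension vanishes on $K$. So $\delta\mu_N$ is the inclusion of $T(N)$, which proves the claim.

Now let $N\subseteq N'$. The ring $E\otimes k\langle N\rangle$ is a retract of $E\otimes k\langle N'\rangle$, so $L_N\subseteq L_{N'}$ and $L_N(G)\subseteq L_{N'}(G)$. The injective map $\mu_N$ then factors as $T(N)\to T(N')\to L_{N'}(G)$. Hence $T(N)\to T(N')$ is injective. ∎

**Corollary 3.3.** *For every $H\le G$, the map $E\rtimes H\to E(H)$ is étale. If $H=H_1*_{H_0}H_2$, then $E(H)=E(H_1)\circ_{E(H_0)}E(H_2)$.*

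*Proof.* By Shapiro's lemma and flatness,
$$H_1(H;K\otimes_EK)=\operatorname{Tor}_1^{kG}(K\otimes_EK,k[G/H])=0.$$
Now (4) gives the first assertion.

Put $K_H=E(H)$. Then $H_1(H;K_H\otimes_EK_H)=0$. The Mayer–Vietoris sequence of the amalgam shows that $K_H\otimes_{E(H_0)}K_H$ injects into $\bigoplus_{i=1,2}K_H\otimes_{E(H_i)}K_H$. Apply Lemma 2.2. ∎

Given division rings $E\subseteq L$, take copies $L_n$ of $L$ for $n\in\mathbb Z$, with $L_0=L$. Let $\Lambda$ be $\mathcal U$ of their coproduct over $E$, and let $s$ be the shift automorphism of $\Lambda$. If $E\subseteq L$ are $G$-fields, then $\Lambda$ is a $G$-field and $s$ commutes with $G$. Thus $s$ extends to an automorphism of $\Lambda(G)$ fixing $G$.

**Lemma 3.4.** *For every $H\le G$, the fixed ring of $s$ on $\Lambda(H)$ is $E(H)$.*

*Proof.* Let $f\in\Lambda(H)$ be fixed. For some $m$, it lies in the division ring generated by $H$ and the $L_n$ with $|n|\le m$. By shifting, it also lies in the division ring generated by $H$ and the $L_n$ with $n>m$.

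Let $\omega=1\otimes1\in\Lambda(H)\otimes_{E(H)}\Lambda(H)$. Define a derivation $\delta$ on $\Lambda$ by $\delta(x)=x\omega-\omega x$ on $L_n$ for $n\le m$, and $\delta=0$ on $L_n$ for $n>m$. It is $H$-equivariant, because $\omega$ commutes with $H$. By Corollary 3.3 it extends to $\Lambda(H)$ with $\delta(H)=0$.

The two descriptions of $f$ give $f\omega-\omega f=\delta(f)=0$. Hence $f\in E(H)$. ∎

**Lemma 3.5.** *For every $kG$-module $N$, the natural map $N\otimes K\to T(N)$ is injective. Consequently, elements of distinct left cosets of $H\le G$ are right linearly independent over $E(H)$. In particular, $E\rtimes G$ embeds in $E(G)$, and $G$ is torsion-free.*

*Proof.* Lemma 3.4 with $H=1$, together with Lemma 2.3, shows that $L\otimes_EK\to L(G)$ is injective for every $G$-field $L\supseteq E$. The composite of $N\otimes K\to T(N)$ with $\mu_N$ is the restriction of $L_N\otimes_EK\to L_N(G)$ to $(N\otimes E)\otimes_EK$. So it is injective.

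For $N=k[G/H]$, the map is $gH\otimes f\mapsto g\otimes g^{-1}f\in K\otimes_{E(H)}K$. This gives the second assertion, and $H=1$ gives the last. ∎

Let $G_1,G_2$ have systems, and let $\sigma:H_1\to H_2$ be an isomorphism between subgroups $H_i\le G_i$. Call $\sigma$ *compatible* if the following holds. Whenever $E_i$ is a $G_i$-field and $\varphi:E_1\to E_2$ is a $\sigma$-equivariant isomorphism, $\varphi$ and $\sigma$ extend to an isomorphism $E_1(H_1)\to E_2(H_2)$. In particular, a compatible $\sigma$ extends to $k(H_1)\to k(H_2)$.

**Lemma 3.6.** *The following isomorphisms between subgroups of $G$ are compatible:*

1. *the identity of any subgroup $H$;*
2. *any isomorphism of infinite cyclic subgroups;*
3. *any isomorphism with domain $H_1*_{H_0}H_2$ whose restrictions to $H_1$ and $H_2$ are compatible.*

*Proof.* (1) Let $\varphi:E_1\to E_2$ be an $H$-equivariant isomorphism of $G$-fields, and put $L'=E_1\circ_kE_2$. For a coset $\alpha=gH$, let $\varphi_\alpha=g\varphi g^{-1}$. Let $N_\alpha$ be the $L'$-bimodule generated by $t_\alpha$ subject to
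$$t_\alpha e=\varphi_\alpha(e)t_\alpha\qquad(e\in E_1).$$
This is a tensor product of two copies of $L'$ over a division ring, so $t_\alpha\ne0$.

Let $L$ be $\mathcal U$ of the tensor ring of $\bigoplus_\alpha N_\alpha$ over $L'$. It is a $G$-field, with $g\cdot t_\alpha=t_{g\alpha}$. In $L(G)$, conjugation by $t_H$ fixes $H$ and induces $\varphi$ on $E_1$. This is the required isomorphism.

(2) For infinite cyclic $H$, Lemma 3.5 shows that $E(H)$ is the Ore field of fractions of $E\rtimes H$.

(3) This follows from Corollary 3.3. ∎

A system on $G'\ge G$ *extends* the system on $G$ if, for every $G'$-field $E$, the subring $E(G)$ of $E(G')$ is the given one. Compatible isomorphisms remain compatible in such extensions.

**Proposition 3.7.** *Let $G'=G_1*_HG_2$, where $G_1,G_2$ have systems and the amalgamating isomorphism is compatible. Then*
$$E(G')=E(G_1)\circ_{E(H)}E(G_2)$$
*defines a system on $G'$ extending both.*

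*Proof.* Write $K_i=E(G_i)$ and $K_0=E(H)$. Take homology with coefficients in $E(G')\otimes_EE(G')$. By (4), $H_1(G_i)$ vanishes. By Lemma 2.2, $H_0(H)\to H_0(G_1)\oplus H_0(G_2)$ is injective. So $H_1(G')=0$ by Mayer–Vietoris, and $E\rtimes G'\to E(G')$ is étale.

It remains to prove functoriality. Let $E\subseteq L$ be $G'$-fields and take $\Lambda,s$ as above. Put $K'=\Lambda(G')$, $K_i'=\Lambda(G_i)$ and $K_0'=\Lambda(H)$. Let $K\subseteq K'$ be the division subring generated by $K_1$ and $K_2$.

The automorphism $s$ acts on $K'$ and fixes $K$. By Lemmas 3.4 and 2.3, $K\otimes_{K_0}K_0'$ embeds in $K'$. Using Lemma 2.2 for the last arrow, we get
$$K\otimes_{K_0}K\ \hookrightarrow\ (K\otimes_{K_0}K_0')\otimes_{K_0'}K'\ \hookrightarrow\ K'\otimes_{K_0'}K'\ \hookrightarrow\ \bigoplus_{i=1,2}K'\otimes_{K_i'}K'.$$
This composite factors through $\bigoplus_iK\otimes_{K_i}K$. So $K=K_1\circ_{K_0}K_2$ by Lemma 2.2.

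A full matrix over $K_1*_{K_0}K_2$ is therefore invertible over $K'$. The map to $K'$ factors through $L(G_1)*_{L(H)}L(G_2)$, so the matrix remains full over that ring. This gives the embedding $E(G')\to L(G')$. ∎

The group $\mathbb Z$ has a system, given by Ore localization, which is flat. The union of a chain of systems is a system, because homology commutes with direct limits. Hence **the free group of countably infinite rank has a system**.

## 4. The pregeometry

Let $G$ have a system and put $D=k(G)$. Let $I_G$ be the augmentation ideal of $kG$, and define
$$V(G)=D\otimes_{kG}I_G,\qquad dg=1\otimes(g-1).$$
Then $d(gh)=dg+g\,dh$, and $d$ is the universal cocycle from $G$ to a left $D$-vector space. For $A\subseteq G$, set
$$\mathrm{cl}(A)=\{g\in G: dg\in\operatorname{span}_D(dA)\}.$$
This is a pregeometry whose closed sets are subgroups. A set $Y$ is a basis exactly when every function from $Y$ to a $D$-space extends uniquely to a cocycle. In particular, a free basis of a free group is a basis.

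The next lemma says that the linear relations within a closed subgroup have coefficients in that subgroup's own division ring.

**Lemma 4.1.** *Let $Z$ be independent and $C=\mathrm{cl}(Z)$. If $h\in C$ and $dh=\sum_{z\in Z}\lambda_z\,dz$, then every $\lambda_z$ lies in $k(C)$.*

*Proof.* Take $E=k$ in Section 3. Write $S(N)=D\otimes_{kG}N$ and $V=V(G)$. Let $U=V/\operatorname{span}_D(dZ)$, and let $\xi:G\to U$ be the induced cocycle. Form the $G$-module $\tilde U=kt\oplus U$ with $gt=t+\xi(g)$. The stabilizer of $t$ is $C$.

Given another cocycle $\eta:G\to U'$ into a $D$-space, form $\tilde U'=kt'\oplus U'$ in the same way. Let $J$ be the kernel of the natural map $\tilde U\otimes\tilde U'\to k$. There is an exact sequence
$$0\to\tilde U\otimes U'\to J\to U\to0.$$
By étaleness, $\operatorname{Tor}_1^{kG}(D,U)=0$. So applying $S$ gives an exact sequence
$$0\to T(\tilde U)\otimes_DU'\to S(J)\to U\to0.\tag{5}$$
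By Lemma 3.5, $\tilde U\otimes U'$ embeds in $T(\tilde U)\otimes_DU'$. Hence $J$ embeds in $S(J)$. The map
$$\theta(g)=gt\otimes gt'-t\otimes t'\in J\subseteq S(J)$$
is a cocycle, so it is a $D$-linear function of $dg$. We use this twice.

*First take $\eta=\xi$.* Then $\theta$ vanishes on $Z$, so $\theta(g)$ is a linear function of $\xi(g)$. Suppose $\sum q_g\,gt=0$ with $q_g\in k$. Then $\sum q_g=0$ and $\sum q_g\xi(g)=0$, and therefore
$$\sum q_g\,gt\otimes gt=0.$$

It follows that the distinct vectors $gt$ are linearly independent over $k$. Indeed, suppose $v_0=\sum_{i=1}^nq_iv_i$ is a shortest relation among them. Then $v_0\otimes v_0=\sum q_i\,v_i\otimes v_i$. Comparing coefficients gives $n=1$ and $q_1=1$, which is impossible.

Thus $k[G/C]$ embeds in $\tilde U$. By Theorem 3.2 and (3), $D\otimes_{k(C)}D$ embeds in $T(\tilde U)$, with $1\otimes1$ mapping to $\tau=(1\otimes1)\otimes t$. Hence the centralizer of $\tau$ in $D$ is $k(C)$.

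*Now take $\eta=d$.* For $c\in C$ we have $\theta(c)=\tau\otimes dc\in T(\tilde U)\otimes_DV$. By linearity and (5),
$$\sum_z\lambda_z\tau\otimes dz=\theta(h)=\tau\otimes dh=\sum_z\tau\lambda_z\otimes dz.$$
The $dz$ are independent, so each $\lambda_z$ commutes with $\tau$. ∎

**Lemma 4.2.** *Let $C$ be closed, let $\xi$ be $d$ modulo $\operatorname{span}_D(dC)$, and let $a\notin C$. If a subgroup $B$ satisfies $\xi(B)\subseteq k(B)\xi(a)$, then*
$$\langle B,C\rangle=B*_{B\cap C}C.$$
*In particular, $\langle C,a\rangle=C*\langle a\rangle$.*

*Proof.* Suppose not, and take a nontrivial element of least length in the kernel of $B*_{B\cap C}C\to G$. After conjugation, it has the form $b_1c_1\cdots b_nc_n$ with $n\ge1$, $b_i\in B\setminus C$ and $c_i\in C\setminus B$.

Put $p_i=b_1c_1\cdots b_{i-1}c_{i-1}$. The cosets $p_iB$ in $G$ are distinct. Otherwise $b_ic_i\cdots b_{j-1}c_{j-1}=b\in B$ for some $i<j\le n$, and multiplying by $b^{-1}$ would give a shorter nontrivial element of the kernel.

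Write $\xi(b_i)=\lambda_i\xi(a)$ with $0\ne\lambda_i\in k(B)$. The cocycle identity gives $\sum p_i\lambda_i=0$, contrary to Lemma 3.5.

For the last statement, note that $\xi(a^n)=(a^n-1)(a-1)^{-1}\xi(a)$, which is nonzero for $n\neq0$. ∎

## 5. The construction

Let $G$ have a system and let $Y$ be a basis. A *partial automorphism based on $Y$* is a compatible isomorphism $\sigma:B\to B'$ between subgroups of $G$ with the following properties: $Y\subseteq B$, the set $\sigma Y$ is a basis, and for each $b\in B$ there are $\lambda_y\in k(B)$ with
$$db=\sum_{y\in Y}\lambda_y\,dy,\qquad d(\sigma b)=\sum_{y\in Y}\sigma(\lambda_y)\,d(\sigma y).\tag{6}$$
By the cocycle identity, it suffices to check (6) on generators of $B$. The inverse of $\sigma$ is a partial automorphism based on $\sigma Y$. Also $\sigma$ preserves the pregeometry, since the rank of a matrix is unchanged by extending the division ring.

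Call $G'\ge G$ a *good extension* if it has a system extending that of $G$, and every basis of $G$ is a basis of $G'$. Then the pregeometry of $G'$ induces that of $G$, and partial automorphisms of $G$ are partial automorphisms of $G'$.

**Lemma 5.1.** *Every partial automorphism $\sigma:B\to B'$ of $G$ extends, in some good extension $G'$, to a partial automorphism with domain $G$.*

*Proof.* Take a copy $\iota:G\to\iota G$ of $G$ with its system. Let $G'$ be the amalgam of $G$ and $\iota G$ that identifies $\sigma b$ with $\iota b$ for $b\in B$. Give it the system of Proposition 3.7. Then $\sigma$ and $\iota$ agree on $k(B)$.

A function from $\sigma Y=\iota Y$ to a $k(G')$-space extends uniquely to a cocycle on $G$, and uniquely to a cocycle on $\iota G$. By (6), these agree on the amalgamated subgroup. So they define a unique cocycle on $G'$, and $\sigma Y$ is a basis of $G'$.

It follows that $k(G')\otimes_{k(G)}V(G)\to V(G')$ is an isomorphism, so $G'$ is a good extension. The map $\iota$ is compatible, satisfies (6), and extends $\sigma$. ∎

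**Theorem 5.2.** *There is a countable torsion-free group $M$ with a pregeometry $\mathrm{cl}$ and a basis $X=\{x_0,x_1,\dots\}$ such that:*

1. *every closed set $C$ is a subgroup, and $\langle C,a\rangle=C*\langle a\rangle$ for $a\notin C$;*
2. *if $Z$ contains all but finitely many $x_i$, and $Z\sqcup\{a\}$ and $Z\sqcup\{a'\}$ are bases, then some automorphism of $(M,\mathrm{cl})$ fixes $\mathrm{cl}(Z)$ pointwise and sends $a$ to $a'$.*

*Proof.* We build a chain of good extensions $G_0\le G_1\le\cdots$, starting with the free group on $X$. Let $M$ be its union. Then (1) follows from Lemma 4.2.

Call a triple $(Z,a,a')$ as in (2) a *task*. Since $Z$ differs from $X$ by a finite set, there are countably many tasks at each stage, and every task of $M$ appears at some stage.

Fix a task in the current group $G$, and let $C$ be the closure of $Z$ in $G$. An *approximation* is a partial automorphism $\sigma:B\to B'$, based on $Z\cup\{a\}$, that sends $a$ to $a'$ and fixes $B\cap C$ pointwise. By (6), $B'\cap C=B\cap C$. So $\sigma^{-1}$ is an approximation for $(Z,a',a)$. Approximations remain approximations in good extensions. We have three operations.

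*Start.* By Lemma 4.2, there is an isomorphism $C*\langle a\rangle\to C*\langle a'\rangle$ between subgroups of $G$ that fixes $C$ and sends $a$ to $a'$. It is compatible by Lemma 3.6, and satisfies (6) by Lemma 4.1. So it is an approximation.

*Absorb the closure.* Let $\sigma:B\to B'$ be an approximation and put $C_0=B\cap C$. By (6), Lemma 4.2 applies to both $B$ and $B'$. So $\sigma$ and $\mathrm{id}_C$ combine to an isomorphism
$$\langle B,C\rangle=B*_{C_0}C\longrightarrow B'*_{C_0}C=\langle B',C\rangle.$$
Again this is an approximation, by Lemmas 3.6 and 4.1.

*Extend.* If the domain of an approximation contains $C$, apply Lemma 5.1. The result has domain $G$. It is an approximation in $G'$, because the closure of $Z$ in $G'$ meets $G$ in $C$.

Now visit every task infinitely often. On the first visit, start an approximation. On each visit, absorb and extend it, and then absorb and extend its inverse. The union of the approximations for a task is the required automorphism of $M$. ∎

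## 6. Proof of Theorem A

We recall the definition from [BHHKK]. A structure in a countable language with a pregeometry is a *quasiminimal pregeometry structure* if the following hold, where all types are quantifier-free.

- **QM1.** The type of a finite tuple $(a,b)$ determines whether $a\in\mathrm{cl}(b)$.
- **QM2.** The dimension is infinite.
- **QM3.** Closures of finite sets are countable.
- **QM4.** Let $H,H'$ be enumerated countable closed sets with the same type. If $a\notin H$ and $a'\notin H'$, then $Ha$ and $H'a'$ have the same type.
- **QM5.** Let $H,H'$ be as in QM4, or empty. Let $b,b'$ be finite tuples such that $Hb$ and $H'b'$ have the same type. If $a\in\mathrm{cl}(Hb)$, then $Hba$ and $H'b'a'$ have the same type for some $a'$.

**Fact 6.1** ([BHHKK, Theorem 2.3 and Proposition 6.2]; [Ki, Lemma 5.1]). *A quasiminimal pregeometry structure generates a quasiminimal excellent class by taking closed substructures, isomorphic copies and unions of chains of closed embeddings. This class has exactly one model of each dimension. In each model, the automorphisms fixing a set $A$ pointwise are transitive on the complement of $\mathrm{cl}(A)$.*

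Let $M$ be as in Theorem 5.2. Put $\Gamma=\operatorname{Aut}(M,\mathrm{cl})$ and $X_{\ge m}=\{x_i:i\ge m\}$. Until the proof of Theorem A, the set $A$ and all tuples are finite.

**Lemma 6.2.** *Let $u,v$ be tuples of equal length, each independent over $A$. Then some $\gamma\in\Gamma$ sends $u$ to $v$ and fixes $\mathrm{cl}(A\cup X_{\ge m})$ pointwise for some $m$.*

*Proof.* By induction on length, we may assume that $u,v$ are single elements. Choose $m$ with $Auv\subseteq\mathrm{cl}(x_0,\dots,x_{m-1})$. Put $A'=A$ if $v\in\mathrm{cl}(Au)$, and $A'=A\cup\{u^{-1}v\}$ otherwise. In both cases $u,v\notin\mathrm{cl}(A')$ and $\mathrm{cl}(A'u)=\mathrm{cl}(A'v)$.

Choose a basis $Z\sqcup\{u\}$ with $X_{\ge m}\subseteq Z$ and $A'\subseteq\mathrm{cl}(Z)$. Then $Z\sqcup\{v\}$ is also a basis. Apply Theorem 5.2(2). ∎

Write $c\downarrow_Ae$ if $\dim(c/Ae)=\dim(c/A)$. Write $\equiv_A$ for conjugacy under the pointwise stabilizer of $A$ in $\Gamma$. By Lemma 6.2, any tuple can be moved over $A$ to become independent from a prescribed finite set.

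We use the following substitute for Lascar strong types:
$$e\approx_Ae'\iff ec\equiv_Ae'c\ \text{ for every tuple } c\downarrow_Aee'.$$
This is an equivalence relation. To check transitivity for $e\approx_Ae'\approx_Ae''$, move a given $c\downarrow_Aee''$ over $Aee''$ so that $c\downarrow_Aee'e''$. The relation is invariant under the elements of $\Gamma$ fixing $A$.

**Lemma 6.3.**

1. *Let $H\supseteq A$ be closed and infinite-dimensional. For all tuples $e,b$, there is $e^*$ in $H$ with $e^*\approx_Ae$ and $e^*\downarrow_Ab$.*
2. *If $e\approx_Ae'$, $e\downarrow_Ac$ and $e'\downarrow_Ac$, then $ec\equiv_Ae'c$.*

*Proof.* (1) Let $u$ be a basis of $e$ over $A$. Choose $v$ in $H$ of the same length, independent over $Ab$. Take $\gamma$ and $m$ from Lemma 6.2 and put $e^*=\gamma e$. Then $e^*\subseteq\mathrm{cl}(Av)\subseteq H$ and $e^*\downarrow_Ab$.

Let $c\downarrow_Aee^*$. By Lemma 6.2, some $\rho\in\Gamma$ fixes $Aee^*$ and moves a basis of $c$ over $A$ into $X_{\ge m}$. Then $\gamma$ fixes $\rho c$. Hence $\rho^{-1}\gamma\rho$ fixes $Ac$ and sends $e$ to $e^*$.

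(2) By (1), choose $e^*\approx_Ae$ with $e^*\downarrow_Acee'$. Then $c\downarrow_Aee^*$ and $c\downarrow_Ae'e^*$. So $ec\equiv_Ae^*c\equiv_Ae'c$. ∎

Call a partial map of $M$ *elementary* if each of its finite restrictions extends to an element of $\Gamma$.

**Lemma 6.4.** *Let $H$ be closed and infinite-dimensional, and let $f$ be elementary with domain $Hb$. For every $a\in\mathrm{cl}(Hb)$, the map $f$ extends to an elementary map on $Hba$.*

*Proof.* Choose a finite $A\subseteq H$ with $a\in\mathrm{cl}(Ab)$ and $b\downarrow_AH$. Put $e=ba$, and choose $e^*\approx_Ae$ in $H$. Let $\gamma\in\Gamma$ agree with $f$ on $Ae^*b$. We show that extending $f$ by $a\mapsto\gamma a$ works.

Let $c$ be a tuple in $H$ containing $Ae^*$, and let $\gamma'\in\Gamma$ agree with $f$ on $cb$. Put $e'=\gamma'^{-1}\gamma e$. Since $\gamma'^{-1}\gamma$ fixes $Ae^*b$, we have $e'\approx_Ae^*\approx_Ae$ and $e'\subseteq\mathrm{cl}(Ab)$.

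Thus both $e$ and $e'$ are independent from $c$ over $A$. By Lemma 6.3(2), some $\rho\in\Gamma$ fixes $c$ and sends $e$ to $e'$. Then $\gamma'\rho$ agrees with $f$ on $cb$ and sends $a$ to $\gamma a$. ∎

*Proof of Theorem A.* Let $M_0=\mathrm{cl}(x_0,x_2,x_4,\dots)$. Expand the group $M$ by a predicate for each $\Gamma$-orbit of tuples and a constant for each element of $M_0$. This language is countable. Give $M$ the localized pregeometry $\mathrm{cl}_0(A)=\mathrm{cl}(M_0\cup A)$.

A partial map $f$ preserves quantifier-free types exactly when $f\cup\mathrm{id}_{M_0}$ is elementary. This gives QM1. Axioms QM2 and QM3 are clear. QM4 follows from Lemma 6.2, applied to finite restrictions. Every $\mathrm{cl}_0$-closed set is closed and infinite-dimensional for $\mathrm{cl}$, so Lemma 6.4 gives QM5. For the empty set, use $H=M_0$.

Apply Fact 6.1, and let $G$ be the model of uncountable dimension $\kappa$. It has cardinality $\kappa$ and satisfies (2). Every finite subset of $G$ lies in a closed copy of $M$. So $G$ is a torsion-free group satisfying (1).

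By (2), $G$ is quasiminimal. By (1), the centralizer of any $g\ne1$ lies in the countable set $\mathrm{cl}(g)$. The conjugacy class of $g$ is therefore uncountable, hence co-countable. Any two such classes meet, which proves (3). ∎

## 7. Proof of Theorem B

We follow the same plan, with derivations in place of cocycles. A homological condition on embeddings takes the place of Theorem 3.2.

A *system on a division ring $D$* assigns to each division ring $E$ an étale map $D\otimes E\to D[E]$, such that embeddings $E\to L$ extend to $D[E]\to D[L]$ over $D$. For a division subring $H\subseteq D$, let $H[E]$ be the division subring generated by $H$ and $E$. Call $H$ *étale* if $H\otimes E\to H[E]$ is étale for all $E$.

If $H$ is étale, the proof of Lemma 3.4 shows that $H[\Lambda]^s=H[E]$. The only change is that the values of $\delta$ commute with $H$, so that $\delta$ extends by zero on $H$ to $H\otimes\Lambda$. Taking $H=k$ and using Lemma 2.3, we get
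$$D[E]\otimes_EL\hookrightarrow D[L],\qquad\text{and in particular}\qquad D\otimes L\hookrightarrow D[L].\tag{7}$$

Call the system *symmetric* if $D[E]=E[D]$, as rings over $D\otimes E$, whenever $E$ has a system. The field $k(x)$ has the system $E\mapsto E(x)$. It is symmetric by (7) and the uniqueness of Ore localization.

**Lemma 7.1.** *Let $D_1,D_2$ have symmetric systems that agree on a common étale subring $H$. Then $D=D_1\circ_HD_2$ has the symmetric system $D[E]=D_1[E]\circ_{H[E]}D_2[E]$.*

*Proof.* Functoriality is proved exactly as in Proposition 3.7. Applied to $k\to E$, it gives the map $D\to D[E]$.

A derivation on $D\otimes E$ into a $D[E]$-bimodule restricts to each $D_i\otimes E$, and so extends to each $D_i[E]$. These extensions agree on $H[E]$ and extend to $D[E]$. By uniqueness, the result extends the original derivation. So we have a system.

Now suppose $E$ has a system. Consider a derivation from $E[D_1]*_{E[H]}E[D_2]$ into an $E[D]$-bimodule. Its restriction to $D_1*_HD_2$ extends to $D$. This combines with its restriction to $E$ to give a derivation on $D\otimes E$, since the required commutation holds on generators. That derivation extends to $E[D]$. By Lemma 2.2,
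$$E[D]=E[D_1]\circ_{E[H]}E[D_2]=D[E].\qquad∎$$

Let $D$ have a symmetric system. Put $F=D^{\mathrm{op}}$, $R=D^e=D\otimes F$ and $P=D[F]$. The ring $F$ has the system $F[E]=D[E^{\mathrm{op}}]^{\mathrm{op}}$. So, by symmetry, the anti-automorphism of $R$ exchanging its two factors extends to $P$.

Regard $D$-bimodules as left or right $R$-modules. Call a bimodule *torsion-free* if it embeds in a $P$-vector space. By the preceding remark, the side does not matter.

Give $D$ the pregeometry of linear dependence of the differentials $da\in P\otimes_R\Omega_{D/k}$. Its closed sets are division subrings.

**Lemma 7.2.** *If $Y$ is torsion-free and $N$ is any bimodule, then $N\otimes_DY$ is torsion-free. For $K=D[E]$, the right $R$-module $Y_E=K\otimes_EK$, with $(u\otimes v)(a\otimes b^{\mathrm{op}})=ua\otimes bv$, is torsion-free.*

*Proof.* Any $(E,F)$-bimodule $U$ embeds in a division ring $L$ containing $E$ and $F$. Indeed, put $L'=E\circ_kF$ and take $\mathcal U$ of the tensor ring of $L'\otimes_EU\otimes_FL'$. By (7), the right $R$-module $D[E]\otimes_EU$ embeds in the $P$-space $D[L]$.

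Taking $U=K$ proves the second assertion. For the first we may assume $Y=P$. Then take $E$ to be a copy of $F$ and $U=N$, since $N\otimes_DP=P\otimes_FN$. ∎

Call $H\subseteq D$ *strong*, written $H\le D$, if $\operatorname{Tor}_1^R(Y,\Omega_{D/H})=0$ for all torsion-free $Y$. For division subrings $H_0\subseteq H\subseteq D$, there is an exact sequence
$$0\to R\otimes_{H^e}\Omega_{H/H_0}\to\Omega_{D/H_0}\to\Omega_{D/H}\to0.\tag{8}$$
Here $R$ is free over $H^e$, and restriction to $H$ preserves torsion-freeness. We obtain three facts.

**(a)** *A strong subring $H$ is étale, and its own pregeometry is the induced one.* By (8), the map $Y\otimes_{H^e}\Omega_{H/k}\to Y\otimes_R\Omega_{D/k}$ is injective for torsion-free $Y$. The case $Y=P$ gives the statement about pregeometries. For $Y=Y_E$, formula (1) with $B=E$ shows that $\operatorname{Tor}_1^{H\otimes E}(K,K)$ embeds in $\operatorname{Tor}_1^{D\otimes E}(K,K)=0$.

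**(b)** *Strongness is transitive.* This follows from (8).

**(c)** *If $H\le D_1$ and $H\le D_2$ in Lemma 7.1, then $D_1,D_2\le D$.* Indeed, $\Omega_{D/D_1}=R\otimes_{D_2^e}\Omega_{D_2/H}$, and symmetrically.

**Lemma 7.3.** *Suppose $k\le D$. Let $H$ be closed and $a\notin H$. Then $H(a)\le D$. Moreover, for every $E$,*
$$H(a)[E]=\mathcal U\big(H[E]*_E(E\otimes k[x])\big),\qquad x\mapsto a.$$

*Proof.* *Step 1: $\operatorname{Tor}_1^R(Y,Y')=0$ for torsion-free $Y,Y'$.*

Let $N$ be any bimodule. Tensoring a free bimodule resolution of $D$ with $N$ over $D$ gives a free resolution of $N$. Hence
$$\operatorname{Tor}_2^R(Y,N)=\operatorname{Tor}_2^R(N\otimes_DY,D)=\operatorname{Tor}_1^R(N\otimes_DY,\Omega_{D/k})=0,$$
by Lemma 7.2 and $k\le D$. The same holds with the two arguments exchanged. Embedding $Y$ and $Y'$ in $P$-spaces, we see that $\operatorname{Tor}_1^R(Y,Y')$ embeds in a sum of copies of $\operatorname{Tor}_1^R(P,P)=0$.

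*Step 2: $H\le D$.*

Let $U$ be the quotient of $P\otimes_R\Omega_{D/k}$ by the span of $dH$. Let $\xi:D\to U$ be the induced derivation, whose kernel is $H$. Form the bimodule $\tilde U=tD\oplus U$ with $bt=tb+\xi(b)$, and let $J=\ker(\tilde U\otimes_D\tilde U\to D)$. There is an exact sequence
$$0\to\tilde U\otimes_DU\to J\to U\to0.$$
Lemma 7.2 and $\operatorname{Tor}_1^R(P,U)=0$ show that $J$ embeds in $P\otimes_RJ$.

The derivation $b\mapsto bt\otimes t-t\otimes tb$ into $P\otimes_RJ$ vanishes on $H$, so it factors through $\xi$. As in Lemma 4.1, it follows that
$$\sum a_itb_i=0\quad\Longrightarrow\quad\sum a_it\otimes tb_i=0.$$

Suppose $tb_0=\sum_{i\ge1}a_itb_i$, where the $tb_i$ with $i\geq 1$ are left independent over $D$. Then
$$\sum ta_i\otimes tb_i=t\otimes tb_0=\sum a_it\otimes tb_i.$$
So all $a_i$ lie in $H$. Projecting to $D$ gives $b_0=\sum a_ib_i$. This proves that the map $D\otimes_HD\to\tilde U$, $b\otimes c\mapsto btc$, is injective. Hence $\Omega_{D/H}$ embeds in $U$, and Step 1 gives $H\le D$.

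*Step 3: adjoining $a$.*

Since $a\notin H$, there is a derivation $\partial:D\to P$ with $\partial H=0$ and $\partial a=1$. So for torsion-free $Y$, the map
$$Y\to Y\otimes_R\Omega_{D/H},\qquad y\mapsto y\otimes(a\otimes1-1\otimes a)$$
is injective. Taking $Y=R$ gives an exact sequence $0\to R\to\Omega_{D/H}\to\Omega_{D/H(a)}\to0$. Its long exact sequence then gives $H(a)\le D$.

Finally, put $K=D[E]$. The derivation $b\mapsto(1\otimes1)\otimes\partial b$ from $D$ to $Y_E\otimes_RP$ extends by zero on $E$ to $K$. The extension vanishes on $H[E]$. Since $Y_E$ embeds in $Y_E\otimes_RP$, it follows that
$$K\otimes_EK\to\Omega_{K/H[E]},\qquad u\otimes v\mapsto ua\otimes v-u\otimes av$$
is injective.

The ring $R'=H[E]*_E(E\otimes k[x])$ is the tensor ring of $H[E]\otimes_EH[E]$ over $H[E]$, so it is a fir. By (1), the kernel of the displayed map is $\operatorname{Tor}_1^{R'}(K,K)$. Lemma 2.2 completes the proof. ∎

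*Proof of Theorem B.* Let $k$ be a prime field. Start with $D_0=k(x)$. We have $k\le D_0$, because $\Omega_{D_0/k}$ is free. Build a chain of strong extensions $D_n$ with symmetric systems, using two operations justified by Lemma 7.1 and (a)–(c).

- Pass to $D_n\circ_kk(x)$. This adds an independent element.
- Given an isomorphism between strong subrings of $D_n$ that preserves their systems, amalgamate $D_n$ with a copy of itself along it. This extends the isomorphism to one of the same kind with domain $D_n$.

By (a), these isomorphisms preserve the pregeometry. For finite $A\subseteq D_n$ and $a,a'\notin H=\mathrm{cl}(A)$, Lemma 7.3 provides such an isomorphism $H(a)\to H(a')$ over $H$.

Extend each of these isomorphisms, and its inverse, infinitely often. Also use the first operation infinitely often. The union $\Delta$ carries an $\omega$-homogeneous pregeometry. It contains $k(x)\circ_kk(y)$, so it is not commutative.

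Expand $\Delta$ by predicates for the orbits of $\operatorname{Aut}(\Delta,\mathrm{cl})$ on tuples. This makes it a countable atomic model in which the predicates determine $\mathrm{cl}$. A proper closed subset of infinite dimension is an elementary substructure, by homogeneity and the Tarski–Vaught test. It is therefore isomorphic to $\Delta$.

We can thus build a continuous elementary chain $(\Delta_\alpha)_{\alpha<\omega_1}$ of copies of $\Delta$, each proper and closed in the next. At limit stages, use the uniqueness of countable atomic models. In the union, all elements outside $\Delta_\alpha$ have the same type over each finite subset of $\Delta_\alpha$. So the union is a quasiminimal division ring of cardinality $\aleph_1$. ∎
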